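\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Imm}{Im}

\title{Complex structures on $S^2\times S^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every almost complex structure on $S^2\times S^4$ is homotopic to an integrable one. The complex structures are families of $2$-dimensional complex tori over the projective line with six singular fibres, and are obtained by a holomorphic fibre sum. Moreover, by contracting $(-2)$-curves in twistor families of K3 surfaces, we find complex structures on an infinite class of simply connected $6$-manifolds. One of these is homotopy equivalent, but not homeomorphic, to $S^2\times S^4$.
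\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An almost complex structure on a manifold is an endomorphism of the tangent bundle whose square is $-1$, and it is integrable if it comes from a holomorphic atlas. Many closed $4$-manifolds are almost complex but carry no complex structure. Yau asked whether every closed almost complex manifold of real dimension at least $6$ carries one (see \cite[Problem 52]{Ya}). A stronger form of the question asks whether each almost complex structure is homotopic to an integrable one.

In dimension $6$ these questions can be made very explicit for the following manifolds, which were classified by Wall.

\begin{defn}
A \textbf{Wall manifold} is a closed, oriented, simply connected, spin smooth $6$-manifold $M$ with torsion free homology. Its \textbf{invariants} are:
\begin{enumerate}
\item the group $H^2(M,\Z)$ and the Betti number $b_3(M)$, which is even;
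\item the trilinear form $\mu$ on $H^2(M,\Z)$ given by the cup product;
\item the linear form $p_1$ on $H^2(M,\Z)$ given by the first Pontryagin class.
\end{enumerate}
\end{defn}

\begin{thm}{\rm (Wall, \cite{Wa}; see also \cite{OV})}\label{thm:wall}
Two Wall manifolds with isomorphic invariants are orientedly diffeomorphic. The invariants satisfy
$$\mu(y,y,y')\equiv\mu(y,y',y')\bmod 2,\qquad p_1(y)\equiv 4\mu(y,y,y)\bmod 24.$$
The first Chern class is a bijection from the set of homotopy classes of almost complex structures inducing the orientation of $M$ to $2H^2(M,\Z)$.
\end{thm}

The first examples to consider are the products of spheres. Products of two odd-dimensional spheres are complex by \cite{CE}. The only products of two even-dimensional spheres which are almost complex are $S^2\times S^2$, $S^2\times S^4$, $S^2\times S^6$ and $S^6\times S^6$ (see \cite{DS}), and $S^2\times S^4$ is the only one among them having a factor which is not almost complex. By Theorem \ref{thm:wall} it has infinitely many homotopy classes of almost complex structures. It carries no K\"ahler metric, since its form $\mu$ is zero.

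Several constructions of non-K\"ahler structures on Wall manifolds are known, and we refer to \cite{OV} for an overview. Contracting rational curves on a Calabi--Yau threefold and smoothing the nodes gives complex structures on the connected sums of at least two copies of $S^3\times S^3$ (see \cite{Cl}, \cite{Fr}, \cite{LT}). LeBrun \cite{Le} used pull-backs of twistor spaces to find infinitely many complex structures on the product of a K3 surface with $S^2$. In 2026 Alp\"oge announced a complex structure on $S^6$, fibred in complex tori over $\PP^1$ (see \cite{Al} and Remark \ref{rem:credit}).

Our first result answers the strong form of Yau's question for $S^2\times S^4$.

\begin{thm}\label{thm:main}
Every almost complex structure on $S^2\times S^4$ is homotopic to an integrable one. More precisely, for every integer $k\geq 0$ there is a compact complex threefold $X_k$ such that:
\begin{enumerate}
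\item $X_k$ is diffeomorphic to $S^2\times S^4$;
\item $c_1(X_k)$ is $2k$ times a generator of $H^2(X_k,\Z)$;
\item there is a holomorphic map $X_k\ra\PP^1$ with six singular fibres, whose other fibres are complex tori.
\end{enumerate}
\end{thm}

The proof takes up Sections \ref{sec:periods} and \ref{sec:threefold}. Its main ingredient is Proposition \ref{prop:sum}, a holomorphic fibre sum for families of unpolarized tori. It allows us to assemble a family with large monodromy group from explicit families with abelian monodromy. The topology of the total space is computed in Proposition \ref{prop:topology}, and the threefolds $X_k$ are defined in Section \ref{subsec:proofmain}.

\begin{remark}\label{rem:credit}
{\rm Two ideas that we use already appear in \cite{Al}: producing the Euler characteristic from a toric fibre in a family of non-algebraic $2$-tori over $\PP^1$, and killing the remaining part of the fundamental group by regluing fibres with translations. We understand that a variant of that example has been announced for $S^2\times S^4$ as well. We have not been able to consult these announcements and we use none of their results. In particular we claim no priority for the existence of a single complex structure on $S^2\times S^4$: the content of Theorem \ref{thm:main} is that all the homotopy classes are realized.}
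\end{remark}

The threefolds constructed from tori have $\mu=0$ and $p_1=0$. In the second part of the paper we replace tori by K3 surfaces and obtain manifolds with non-zero invariants.

\begin{thm}\label{thm:K3}
Let $M$ be a Wall manifold with $b_2(M)\leq 3$. Suppose that there is a primitive class $x\in H^2(M,\Z)$ with $x^2=0$ and $p_1(x)=\pm 48$. Then for every sufficiently large integer $n$ the manifold $M$ carries a complex structure with $c_1c_2=48(n+1)$.
\end{thm}

There is no condition on $b_3(M)$, nor on the remaining values of $\mu$ and $p_1$. Theorem \ref{thm:K3} is proved in Section \ref{sec:K3}. We contract $(-2)$-curves in the fibres of LeBrun's threefolds, and we show in Proposition \ref{prop:smoothing} that the result can always be smoothed. This reduces the theorem to a question about roots of the K3 lattice. The smallest case is the following.

\begin{cor}\label{cor:fake}
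There is a closed smooth manifold which is homotopy equivalent, but not homeomorphic, to $S^2\times S^4$, and which carries a complex structure with $c_1c_2=48(n+1)$ for every $n\geq 1$.
\end{cor}

In \cite{Le} the Chern number $c_1c_2$ is shown to take infinitely many values on a fixed manifold with $b_2=23$. Corollary \ref{cor:fake} shows that this already happens for $b_2=1$ and $b_3=0$.

\section{Periods of families of complex tori}\label{sec:periods}

In this section we describe families of tori over $\PP^1$ by their periods. We first give three explicit examples, and then we show how to add families together.

We fix a free abelian group $\Gamma$ of rank $4$. Let $D\subset\Gr(2,\Gamma_\C)$ be the open set of the planes $P$ with $P\cap\overline P=0$, that is, such that $\Gamma_\R\ra\Gamma_\C/P$ is bijective. Then $D\simeq GL(\Gamma_\R)/GL_2(\C)$ is the space of complex structures on $\Gamma_\R$. It has two connected components, one for each orientation. For a meromorphic function $\varphi$ we write
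$$\ell(\varphi):=\frac{\log\varphi}{2\pi i},\qquad\text{so that}\qquad \Imm\ell(\varphi)=-\frac{\log|\varphi|}{2\pi}.$$

\subsection{Period data}

\begin{defn}\label{def:datum}
A \textbf{period datum} consists of a finite set $\Sigma\subset\PP^1$, a trivial holomorphic vector bundle $E$ of rank $4$ on $\PP^1$, a local system of free abelian groups $\mathcal L\subset E$ on $\PP^1\setminus\Sigma$ with $\mathcal L\otimes\OO=E$, and a quotient bundle $\pi:E\ra V$ of rank $2$ on $\PP^1$, subject to the following conditions.
\begin{enumerate}
\item For $z\notin\Sigma$ the map $\mathcal L_z\otimes\R\ra V_z$ is bijective.
\item For each point of $\Sigma$ there are an integer $r\in\{1,2\}$, a coordinate $t$ centred at the point, and a holomorphic frame $a_1,a_2,d_1,d_2$ of $E$ around it, such that:
\begin{itemize}
\item $\mathcal L$ is spanned by $a_1,\ a_2,\ d_1+\ell(t)a_1,\ d_2+(r-1)\ell(t)a_2$;
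\item $\pi(a_1),\pi(a_2)$ is a frame of $V$;
\item if $r=1$, the matrix $\tau(t)$ defined by $\pi(d_j)=\sum_i\tau_{ij}\pi(a_i)$ satisfies $\Imm\tau_{22}(0)\neq 0$.
\end{itemize}
\end{enumerate}
We call $r$ the \textbf{rank} of the point. The \textbf{type} of the datum is $(s_1,s_2,\deg V)$, where $s_r$ is the number of points of rank $r$.
\end{defn}

We always fix an identification of $\Gamma$ with the pull-back of $\mathcal L$ to the universal cover of $\PP^1\setminus\Sigma$. The datum then has a monodromy group $G\subset SL(\Gamma)$, and $\ker\pi$ defines a multivalued map from $\PP^1\setminus\Sigma$ to $D$. We call the values of this map the \emph{values} of the datum. They all lie in the same component of $D$.

\begin{remark}\label{rem:open}
{\rm Near a point of $\Sigma$, condition (1) says that the real matrix
$$\Imm\tau(t)+\Imm\ell(t)\begin{pmatrix}1&0\\0&r-1\end{pmatrix}$$
is invertible. As $t\ra0$, its determinant is asymptotic to $(\Imm\ell(t))^2$ if $r=2$ and to $\Imm\ell(t)\cdot\Imm\tau_{22}(0)$ if $r=1$. Hence (2) implies (1) on a punctured disc. If $\pi$ depends holomorphically on a parameter, then (2) is an open condition, and the radius of this disc can be chosen locally uniformly in the parameter.}
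\end{remark}

In the three examples below we take $E=\Gamma\otimes\OO$, and $z$ is the coordinate of $\PP^1$.

\begin{example}\label{ex:twistor}
{\rm Let $p_1,p_2$ be a basis of a plane $P\in D$, and set
$$P_z:=\langle p_1+z\overline p_2,\ p_2-z\overline p_1\rangle.$$
These planes form one of the two families of isotropic planes of the Euclidean metric on $\Gamma_\R$ given by $p_i\cdot p_j=0$ and $p_i\cdot\overline p_j=\delta_{ij}$. So they lie in $D$ and form an orbit of the corresponding group $SO(4)$. This orbit is a \emph{twistor line} through $P$, and the associated family of tori goes back to Blanchard \cite{Bl}. Taking $\Sigma=\emptyset$, $\mathcal L=\Gamma$ and $V_z=\Gamma_\C/P_z$ we get a datum of type $(0,0,2)$ with trivial monodromy.}
\end{example}

\begin{example}\label{ex:A}
{\rm Let $a_1,a_2,d_1,d_2$ be a basis of $\Gamma$, let $m>0$, and let $\lambda\in\C$ be close to $1$. Set $\varphi_1=1-z$ and $\varphi_2=1-\lambda z$. Let $\mathcal L$ be spanned by
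$$a_1,\quad a_2,\quad d_1+\ell(\varphi_1)a_1,\quad d_2+\ell(\varphi_2)a_2,$$
which we identify with the given basis of $\Gamma$. Let $V=\OO^{2}$ and
$$\pi(a_1)=(1,0),\quad\pi(a_2)=(0,1),\quad\pi(d_1)=(im,im),\quad\pi(d_2)=(-im,im).$$
If $y_j=\Imm\ell(\varphi_j)$, then condition (1) reads
\begin{equation}\label{eq:det}
(m+y_1)(m+y_2)+m^2\neq0.
\end{equation}
This is clear unless the product is negative. In that case $R:=e^{2\pi m}$ lies between $|\varphi_1|$ and $|\varphi_2|$. For $|\lambda-1|\leq 1/2$ this gives $|z|\leq 2(1+R)$, so both $|\varphi_j|$ differ from $R$ by at most $2(1+R)|\lambda-1|$. Hence both factors $m+y_j$ tend uniformly to $0$ as $\lambda\ra1$, and \eqref{eq:det} holds everywhere if $\lambda$ is close enough to $1$.

Condition (2) holds at $\infty$ with $r=2$. If $\lambda\neq1$, it holds at $1$ and at $1/\lambda$ with $r=1$, because $|\varphi_2(1)|$ and $|\varphi_1(1/\lambda)|$ are smaller than $R$. If $\lambda=1$, it holds at $1$ with $r=2$. Let $T_j\in SL(\Gamma)$ send $d_j$ to $d_j+a_j$ and fix the other basis vectors. We obtain:
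\begin{itemize}
\item for $\lambda\neq1$, a datum of type $(2,1,0)$ with $G=\langle T_1,T_2\rangle$;
\item for $\lambda=1$, a datum of type $(0,2,0)$ with $G=\langle T_1T_2\rangle$.
\end{itemize}
In both cases, at $z=0$ the datum takes the value
\begin{equation}\label{eq:value}
\langle d_1-im(a_1+a_2),\ d_2-im(a_2-a_1)\rangle.
\end{equation}}
\end{example}

If $a\in\Gamma$ and $\alpha\in\Gamma^*$ are primitive and $\alpha(a)=0$, we let $T_{a,\alpha}$ be the transvection $v\mapsto v+\alpha(v)a$.

\begin{example}\label{ex:B}
{\rm Given $T_{a,\alpha}$, choose a basis $a,b,c$ of $\ker\alpha$ and a vector $d$ with $\alpha(d)=1$. Let $\mathcal L$ be spanned by $a,b,c,d+\ell(z)a$, let $V=\OO(1)^{2}$, and set
$$\pi(a)=(1,z),\quad\pi(b)=(z,-1),\quad\pi(c)=(iz,i),\quad\pi(d)=(i,-iz).$$
Let $z\in\C^*$ and $y=\Imm\ell(z)$. A real relation among the images of the generators of $\mathcal L_z$ can be written
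$$u+iq(1+y)+\xi z=0,\qquad z\bigl(u+iq(y-1)\bigr)-\overline\xi=0.$$
Here $q\in\R$ is the coefficient of the last generator, the real and imaginary parts of $\xi$ are those of $b$ and $c$, and $u-q\operatorname{Re}\ell(z)\in\R$ is that of $a$. Eliminating $\xi$ gives
$$u(1+|z|^2)=0,\qquad q\bigl(1+|z|^2+y(1-|z|^2)\bigr)=0.$$
Since $y(1-|z|^2)\geq0$, the relation is trivial, and condition (1) holds.

The images of $a,b,c$ are $(1,0),(0,-1),(0,i)$ at $0$, and $(0,1),(1,0),(i,0)$ at $\infty$. So condition (2) holds at both points with $r=1$. We obtain a datum of type $(2,0,2)$ with $G=\langle T_{a,\alpha}\rangle$. Exchanging $b$ and $c$ reverses the orientation, so its values can be put in either component of $D$.}
\end{example}

\subsection{Sums of period data}

The following operation corresponds to gluing two families along a common fibre and smoothing the union, in the spirit of \cite{DF}. We perform it on the periods, where it only requires deforming a rational curve in a Grassmannian.

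\begin{prop}\label{prop:sum}
Consider two period data with monodromy groups $G_1$ and $G_2$, and suppose that they take the same value at points $b_1$ and $b_2$ respectively. Then there is a period datum whose type is the sum of the two types and whose monodromy group is $\langle G_1,G_2\rangle$. Moreover, given a value taken by the second datum at a point $b\neq b_2$, the new datum can be chosen to take this value.
\end{prop}

\proof We denote the two data by $(\Sigma_j,E_j,\mathcal L_j,\pi_j)$. Choose coordinates $z$ and $w$ on the two lines vanishing at $b_1$ and $b_2$, and $\rho>0$ such that the closed discs of radius $\rho$ do not meet $\Sigma_1$ and $\Sigma_2\cup\{b\}$. On these discs we identify $\mathcal L_1$ and $\mathcal L_2$ with $\Gamma$, using branches which give the common value.

Let $\Delta=\{|\varepsilon|<\rho^2\}$, and let $\mathcal C\subset\PP^1\times\PP^1\times\Delta$ be the closure of $\{zw=\varepsilon\}$. The fibre $\mathcal C_0$ is the union of the two lines, with $b_1$ identified with $b_2$, while $\mathcal C_\varepsilon\simeq\PP^1$ for $\varepsilon\neq0$. The open sets $U_1=\{|w|<\rho\}$ and $U_2=\{|z|<\rho\}$ cover $\mathcal C$. We pull back $(E_1,\mathcal L_1)$ to $U_1$ by $z$, and $(E_2,\mathcal L_2)$ to $U_2$ by $w$. On $U_1\cap U_2$ both pairs are identified with $(\Gamma\otimes\OO,\Gamma)$. They therefore glue to a vector bundle $\mathcal E$ on $\mathcal C$, and to a local system $\mathcal L\subset\mathcal E$ outside the disjoint sections $\{z\in\Sigma_1\}$ and $\{w\in\Sigma_2\}$.

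The bundle $\mathcal E$ is trivial on both components of $\mathcal C_0$, hence on $\mathcal C_0$. Since $H^1(\mathcal C_0,\OO)=0$, a frame extends to a neighbourhood of $\mathcal C_0$, and after shrinking $\Delta$ we may assume that $\mathcal E$ is trivial. The kernels of $\pi_1$ and $\pi_2$ agree at the node, so they define a map $v:\mathcal C_0\ra\Gr(2,4)$.

The bundle $v^*T_{\Gr}$ is globally generated and $\mathcal C_0$ has arithmetic genus $0$, so
$$H^1(\mathcal C_0,v^*T_{\Gr}(-b))=0.$$
By \cite[Theorem II.1.7]{Ko}, the space of maps from the fibres of $\mathcal C$ to $\Gr(2,4)$ is smooth at $v$, and its map to $\Delta\times\Gr(2,4)$ given by $\varepsilon$ and by the evaluation at $w=b$ is a submersion. Hence, after shrinking $\Delta$, the quotients $\pi_1$ and $\pi_2$ extend to a quotient bundle $\pi:\mathcal E\ra\mathcal V$ which agrees with $\pi_2$ along $\{w=b\}$.

We now restrict to $\mathcal C_\varepsilon$ with $\varepsilon\neq0$ small. By Remark \ref{rem:open}, condition (2) holds, and condition (1) holds in a neighbourhood of the marked sections which does not depend on $\varepsilon$. Outside this neighbourhood (1) is an open condition which holds on a compact part of $\mathcal C_0$, so it holds on $\mathcal C_\varepsilon$ too. We have thus obtained a period datum, and its type is the sum of the two types. Finally, $\mathcal C_\varepsilon$ is the union of two discs, which contain $\Sigma_1$ and $\Sigma_2$ respectively and meet in an annulus on which $\mathcal L$ is constant. So the monodromy group is $\langle G_1,G_2\rangle$.\endproof

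If we allow the degree to grow, a common value is not needed. The first step of the next proof is the twistor connectivity of $D$, for which see also \cite{BI}.

\begin{cor}\label{cor:sum}
Consider two period data with monodromy groups $G_1$ and $G_2$, whose values lie in the same component of $D$. Then there is a period datum with monodromy group $\langle G_1,G_2\rangle$, whose type is the sum of the two types and of $(0,0,2j)$ for some $j\geq0$.
\end{cor}

\proof Call two points of $D$ equivalent if they are joined by a chain of twistor lines. The group $GL(\Gamma_\R)$ permutes the equivalence classes. The stabilizer of the class of $P$ contains the stabilizer $GL_2(\C)$ of $P$ and the group $SO(4)$ of a twistor line through $P$. These generate a connected Lie subgroup, whose Lie algebra contains $\mathfrak{so}_4$, the scalars and a non-zero traceless symmetric matrix. The traceless symmetric matrices form an irreducible representation of $SO(4)$, so this subgroup is $GL^+(\Gamma_\R)$. Hence the equivalence classes are the components of $D$.

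Now join a value of the first datum to a value of the second by a chain of twistor lines. By Proposition \ref{prop:sum} we can add these lines one at a time to the first datum, keeping at each step the next vertex of the chain as a value. At the end we add the second datum.\endproof

\section{The threefold associated to a period datum}\label{sec:threefold}

A period datum defines a holomorphic family of tori $V/\pi(\mathcal L)$ over $\PP^1\setminus\Sigma$. In Section \ref{subsec:fibres} we complete it to a compact threefold, and in Section \ref{subsec:topology} we compute the invariants of this threefold from the monodromy group. Theorem \ref{thm:main} is then proved in Section \ref{subsec:proofmain}.

\subsection{The singular fibres}\label{subsec:fibres}

We use the toric construction of Mumford \cite{Mu} and Nakamura \cite{Na}. Since our tori are not polarized, we include the proof.

\begin{lem}\label{lem:local}
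Let $\Delta$ be a small disc around a point of $\Sigma$ of rank $r$, and let $T$ be the local monodromy. The family $V/\pi(\mathcal L)$ over $\Delta^*$ extends to a proper holomorphic map $f:X_\Delta\ra\Delta$ from a smooth threefold, with central fibre $F_0$ and general fibre $F$, such that:
\begin{enumerate}
\item the quotient map extends to a holomorphic map $V|_\Delta\ra X_\Delta$, and the natural isomorphism $\omega_{X_\Delta}\simeq f^*(\omega_\Delta\otimes\det V^*)$ extends across $F_0$;
\item $F_0$ is reduced and irreducible, with Euler characteristic $2(r-1)$;
\item the map $\Gamma=\pi_1(F)\ra\pi_1(X_\Delta)$ is surjective, and its kernel is $(T-1)\Gamma$, which is primitive of rank $r$;
\item the map $H_2(F,\Z)\ra H_2(X_\Delta,\Z)$ is surjective.
\end{enumerate}
\end{lem}

\proof We use the notation of Definition \ref{def:datum}. The quotient of $V|_{\Delta^*}$ by $\pi(a_1)$ and $\pi(a_2)$ is $(\C^*)^2\times\Delta^*$, with coordinates $z_1,z_2,t$. The two remaining generators give an action of $\Z^2$, in which $m\in\Z^2$ multiplies $z_j$ by
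$$t^{m_j}e^{2\pi i(\tau(t)m)_j}\quad\text{if }j\leq r,\qquad e^{2\pi i(\tau(t)m)_j}\quad\text{if }j>r.$$

Triangulate $\R^r$ by the unit intervals if $r=1$, and by cutting the unit squares along parallel diagonals if $r=2$. The cones over this triangulation of $\R^r\times\{1\}$ define a smooth toric variety $\mathcal T_r$, locally of finite type, with torus coordinates $z_1,\dots,z_r,t$. Each maximal simplex gives a chart $\C^{r+1}$, with coordinates $w_0,\dots,w_r$ such that $t=w_0\cdots w_r$. Let $\mathcal T$ be the part of $\mathcal T_r\times(\C^*)^{2-r}$ lying over $\Delta$. The action of $m$ extends to $\mathcal T$, since it is the composition of a translation of the triangulation with the action of an element of the torus depending holomorphically on $t$.

For $t\neq0$ define $y\in\R^2$ by $y_j=\log|z_j|/\log|t|$ for $j\leq r$ and $y_j=\log|z_j|$ for $j>r$. In a chart, the numbers $\log|w_i|/\log|t|$ are the barycentric coordinates of $(y_1,\dots,y_r)$ with respect to the simplex. This has two consequences. First, $y$ is bounded on $K\setminus\{t=0\}$ for every compact $K\subset\mathcal T$, since there the barycentric coordinates are bounded below and have sum $1$. Second, a set on which $y$ is bounded and which lies over a compact subset of $\Delta$ is relatively compact, since the points over a simplex satisfy $|w_i|\leq1$.

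The element $m$ acts by $y\mapsto y+A_tm$, where $A_t$ converges as $t\ra0$ to an invertible matrix. Indeed the limit is the identity if $r=2$, and it is triangular with diagonal entries $1$ and $-2\pi\Imm\tau_{22}(0)$ if $r=1$. So we may assume that $A_t$ and $A_t^{-1}$ are bounded. By the first consequence above, a relatively compact open set meets only finitely many of its translates. The action is thus properly discontinuous, and it is free because $\Z^2$ is torsion free. We set $X_\Delta:=\mathcal T/\Z^2$. Every orbit with $t\neq0$ meets a fixed region where $y$ is bounded, so by the second consequence and by density $f$ is proper.

The vertex $0$ of the triangulation gives an open subset $(\C^*)^2\times\Delta$ of $\mathcal T$, onto which $V|_\Delta$ maps. The invariant form $d\log z_1\wedge d\log z_2\wedge dt$ has neither zeros nor poles on $\mathcal T$. This proves (1).

The divisor $\{t=0\}$ is reduced, and $\Z^2$ permutes its components transitively. The torus orbits induce a stratification of $F_0$, whose strata of positive dimension have Euler characteristic $0$. There are two strata of dimension $0$ if $r=2$, and none if $r=1$. This proves (2).

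The part of $\mathcal T_r$ over $\Delta$ is simply connected, because its intersection with a chart is star-shaped and is the complement of a proper analytic subset. Its product with $\C^{2-r}$ is therefore the universal cover of $X_\Delta$, with group $\Gamma/\langle a_1,\dots,a_r\rangle$. This proves (3).

Finally, let $X^*=X_\Delta\setminus F_0$. By duality $H_2(X_\Delta,X^*)\simeq H^4(F_0)\simeq\Z$. This group injects into $H_1(X^*)$, since the boundary of the zero section maps to a generator of $H_1(\Delta^*)$. Hence $H_2(X^*)\ra H_2(X_\Delta)$ is surjective. By the Wang sequence, $H_2(X^*)$ is generated by $H_2(F)$ and by the tori
$$\{\theta\,\pi(\gamma)(t)\ |\ \theta\in\R/\Z,\ |t|=\text{const}\},\qquad\gamma\in\ker(T-1).$$
For such $\gamma$ the section $\pi(\gamma)$ is holomorphic on $\Delta$, so by (1) each of these tori bounds a solid torus in $X_\Delta$. This proves (4).\endproof

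Filling in all the points of $\Sigma$ we get a compact threefold with a map to $\PP^1$ and a zero section. We will also need a twisted version. Fix $\gamma\in\Gamma$, a small disc $\Delta_0\subset\PP^1\setminus\Sigma$ with coordinate $t$, and a branch of the identification $\mathcal L\simeq\Gamma$ on it. The multivalued section $\ell(t)\pi(\gamma)$ of $V$ is a single valued holomorphic section of the family of tori over $\Delta_0^*$. We remove the fibre over the centre of $\Delta_0$, and we glue back the family over $\Delta_0$ using the translation by this section. We denote the result by
$$f:X^\gamma\longrightarrow\PP^1,$$
so that $X^0$ is the untwisted threefold. Translations preserve the relative $2$-forms. Hence, if $x\in H^2(X^\gamma,\Z)$ is the class of a fibre, Lemma \ref{lem:local} gives
\begin{equation}\label{eq:c1}
c_1(X^\gamma)=(2+\deg V)\,x.
\end{equation}

\subsection{The topological invariants}\label{subsec:topology}

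If $A$ is a $G$-module, we let $A_G$ be its group of coinvariants, i.e., the quotient of $A$ by the subgroups $(g-1)A$ for $g\in G$.

\begin{prop}\label{prop:topology}
Consider a period datum of type $(s_1,s_2,d)$ with $d$ even, and let $G$ be its monodromy group. Suppose that $(\Gamma^*)_G=0$ and $(\bigwedge^2\Gamma)_G=0$, and that one of the following holds:
\begin{itemize}
\item[(a)] $\Gamma_G=0$ and $\gamma=0$;
\item[(b)] $\Gamma_G$ is infinite cyclic and generated by $\gamma$.
\end{itemize}
Then $X:=X^\gamma$ is a Wall manifold with $b_2=s_1+2s_2-7$, Euler characteristic $2s_2$, $\mu=0$ and $p_1=0$. The class $x$ is primitive in case {\rm (a)} and zero in case {\rm (b)}.
\end{prop}

\proof The Euler characteristic is given by point (2) of Lemma \ref{lem:local}. The rest of the proof has three steps.

\textbf{Step 1.} Let $X^-=f^{-1}(\PP^1\setminus\Delta_0)$, and let $F$ be a smooth fibre. The base of $X^-$ is a disc, so $X^-$ is homotopy equivalent to the union of the local models $X_\Delta$, one for each point of $\Sigma$, glued along $F$. By van Kampen's theorem and Lemma \ref{lem:local} we get $\pi_1(X^-)=\Gamma_G$. Attaching $f^{-1}(\Delta_0)$ kills the boundary of a section over $\Delta_0$. This loop differs by $\pm\gamma$ from the boundary of the zero section of $X^-$, which is contractible in $X^-$. Hence $\pi_1(X)=\Gamma_G/\Z\gamma=0$.

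\textbf{Step 2.} Let $\epsilon\in\{0,1\}$ be the rank of $\Gamma_G$. We take homology with coefficients in an arbitrary field $K$. By points (3) and (4) of Lemma \ref{lem:local}, the space $H_2(X_\Delta,F)$ has dimension $r$, so $H_2(X^-,F)$ has dimension $s_1+2s_2$. The map $H_2(F)\ra H_2(X^-)$ factors through the coinvariants, so it is zero. The exact sequence
$$0\ra H_2(X^-)\ra H_2(X^-,F)\ra H_1(F)\ra H_1(X^-)\ra0$$
gives $\dim H_2(X^-)=s_1+2s_2-4+\epsilon$. Since $H_q(X,X^-)\simeq H_{q-2}(F)$, we also have an exact sequence
$$H_3(X)\ra H_1(F)\ra H_2(X^-)\ra H_2(X)\ra H_0(F)\ra H_1(X^-)\ra0.$$
The first map is Poincar\'e dual to the restriction $H^3(X)\ra H^3(F)$, so its image is $G$-invariant. But $(\Gamma\otimes K)^G=\Hom((\Gamma^*)_G,K)=0$. It follows that
$$\dim H_2(X)=(s_1+2s_2-4+\epsilon)-4+(1-\epsilon)=s_1+2s_2-7.$$
This does not depend on $K$, so $H_2(X,\Z)$ is torsion free. By duality all the homology of $X$ is torsion free, and $X$ is spin by \eqref{eq:c1}. The map $H_2(X)\ra H_0(F)$ is the evaluation of $x$. For every $K$ it is surjective if $\epsilon=0$ and zero if $\epsilon=1$, which gives the assertion about $x$.

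\textbf{Step 3.} Let $U\subset\PP^1$ be an open disc containing at most one point of $\Sigma$. By Lemma \ref{lem:local} the group $H_2(f^{-1}(U),\Q)$ comes from a smooth fibre, so it maps to zero in $H_2(X,\Q)$. Therefore every class in $H^2(X,\Q)$ vanishes on $f^{-1}(U)$. The sphere can be covered by three open sets, each of which is a disjoint union of such discs: it suffices to thicken the vertices, the edges and the faces of a fine triangulation. Hence the product of any three classes in $H^2(X,\Q)$ is zero, that is, $\mu=0$.

Outside the singular fibres $T_X$ is an extension of $f^*T_{\PP^1}$ by $f^*V$. It is topologically trivial there, since $\Sigma\neq\emptyset$. So the first Pontryagin class is Poincar\'e dual to a $2$-cycle contained in the singular fibres. We have just seen that such a cycle is zero in $H_2(X,\Q)$, hence $p_1=0$.\endproof

\subsection{The proof of Theorem \ref{thm:main}}\label{subsec:proofmain}

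Let $e_1,e_2,f_1,f_2$ be a basis of $\Gamma$, and let $e_1^*,e_2^*,f_1^*,f_2^*$ be the dual basis. For a transvection $T=T_{a,\alpha}$ we have
\begin{equation}\label{eq:transv}
(T-1)\Gamma=\Z a,\qquad(T-1)\Gamma^*=\Z\alpha,\qquad(T-1)\textstyle\bigwedge^2\Gamma=a\wedge\ker\alpha.
\end{equation}
The last equality follows from $(T-1)(u\wedge v)=a\wedge(\alpha(u)v-\alpha(v)u)$.

\begin{lem}\label{lem:positive}
For every $k\geq1$ there is a period datum of type $(4,2,2k-2)$ satisfying the hypotheses of Proposition \ref{prop:topology}, case {\rm (a)}.
\end{lem}

\proof We take two copies of Example \ref{ex:A} with $\lambda\neq1$. For the first we choose $(a_1,a_2,d_1,d_2)=(e_1,e_2,f_1,f_2)$ and $m=1$. For the second we choose $(a_1,a_2,d_1,d_2)=(f_1,f_2,-e_2,e_1)$ and $m=1/2$. The relations
$$f_1=i(e_1+e_2),\qquad f_2=i(e_2-e_1)$$
are equivalent to
$$-e_2=\tfrac i2(f_1+f_2),\qquad e_1=\tfrac i2(f_2-f_1),$$
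so the two values \eqref{eq:value} coincide. By Proposition \ref{prop:sum} we get a datum of type $(4,2,0)$. Its monodromy group is generated by the transvections $T_{a,\alpha}$ in the following table.
$$\begin{array}{|c|c|c|}
\hline
a&\alpha&\text{basis of }a\wedge\ker\alpha\\
\hline
e_1&f_1^*&e_1\wedge e_2,\ \ e_1\wedge f_2\\
e_2&f_2^*&e_2\wedge e_1,\ \ e_2\wedge f_1\\
f_1&-e_2^*&f_1\wedge e_1,\ \ f_1\wedge f_2\\
f_2&e_1^*&f_2\wedge e_2,\ \ f_2\wedge f_1\\
\hline
\end{array}$$
The three columns generate $\Gamma$, $\Gamma^*$ and $\bigwedge^2\Gamma$, so by \eqref{eq:transv} the three groups of coinvariants vanish. This settles the case $k=1$. To pass from $k$ to $k+1$, we use Proposition \ref{prop:sum} to add a twistor line through one of the values of the datum. This does not change the monodromy group.\endproof

\begin{lem}\label{lem:zero}
There is a period datum of type $(4,2,d)$, with $d$ even, satisfying the hypotheses of Proposition \ref{prop:topology}, case {\rm (b)}, with $\gamma=f_2$.
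\end{lem}

\proof We take Example \ref{ex:A} with $\lambda=1$, $m=1$ and basis $(e_1,e_2,f_1,f_2)$. Its monodromy $T_0$ fixes $e_j$ and sends $f_j$ to $f_j+e_j$. By Corollary \ref{cor:sum} we can add to it two copies of Example \ref{ex:B}, with values in the appropriate component of $D$ and with
$$(a,\alpha)=(f_1,e_1^*)\qquad\text{and}\qquad(a,\alpha)=(e_1+e_2,\ e_1^*-e_2^*).$$
The resulting type is $(4,2,d)$ with $d$ even.

The images of $T_0-1$ in $\Gamma$ and in $\Gamma^*$ are $\langle e_1,e_2\rangle$ and $\langle f_1^*,f_2^*\rangle$. By \eqref{eq:transv} we get $\Gamma_G=\Gamma/\langle e_1,e_2,f_1\rangle=\Z f_2$ and $(\Gamma^*)_G=0$. The image of $T_0-1$ in $\bigwedge^2\Gamma$ contains
$$e_1\wedge e_2,\qquad e_1\wedge f_2+f_1\wedge e_2,$$
and the two transvections contribute
$$f_1\wedge e_2,\qquad f_1\wedge f_2,\qquad(e_1+e_2)\wedge f_1,\qquad(e_1+e_2)\wedge f_2.$$
These six elements form a basis of $\bigwedge^2\Gamma$.\endproof

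\begin{proof}[Proof of Theorem \ref{thm:main}]
For $k\geq1$ let $X_k$ be the untwisted threefold of the datum of Lemma \ref{lem:positive}. Let $X_0$ be the threefold of the datum of Lemma \ref{lem:zero}, twisted by $f_2$. Each of them has six singular fibres. By Proposition \ref{prop:topology}, $X_k$ is a Wall manifold with $b_2=1$ and Euler characteristic $4$, hence with $b_3=0$, and it has $\mu=0$ and $p_1=0$. By Theorem \ref{thm:wall} it is diffeomorphic to $S^2\times S^4$. For $k\geq1$ the class $x$ generates $H^2(X_k,\Z)$, and $c_1(X_k)=2kx$ by \eqref{eq:c1}. For $k=0$ we have $x=0$, and so $c_1(X_0)=0$.

Now let $J$ be an almost complex structure on $S^2\times S^4$. Then $c_1(J)$ is $2k$ times a generator for some $k\geq0$. Composing with reflections of the two factors, we find a diffeomorphism $S^2\times S^4\ra X_k$ which respects the orientation defined by $J$ and pulls back $c_1(X_k)$ to $c_1(J)$. By Theorem \ref{thm:wall}, the pull-back of the complex structure of $X_k$ is homotopic to $J$.
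\end{proof}

\begin{remark}
{\rm The vanishing of the coinvariants in case (a) is preserved when $G$ is enlarged. So we may add to a datum of Lemma \ref{lem:positive} any number $i$ of copies of Example \ref{ex:B}, and any number $j$ of copies of Example \ref{ex:A} with $\lambda=1$. Proposition \ref{prop:topology} then gives complex structures on the connected sum of $1+2i+4j$ copies of $S^2\times S^4$ and $2i+2j$ copies of $S^3\times S^3$.}
\end{remark}

\section{Contractions of twistor families of K3 surfaces}\label{sec:K3}

We now turn to Theorem \ref{thm:K3}. In Section \ref{subsec:curves} we describe the rational curves in the fibres of a general twistor family. In Section \ref{subsec:smoothing} we show that any finite set of them can be contracted and the resulting nodes smoothed. In Section \ref{subsec:proofK3} we choose the curves so as to obtain prescribed invariants.

We let $\Lambda=U^{\oplus3}\oplus E_8^{\oplus2}$ be the K3 lattice, with $E_8$ negative definite. A \emph{root} is a vector of square $-2$. A \emph{$(-1,-1)$-curve} in a threefold is a smooth rational curve with normal bundle $\OO(-1)^2$.

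\subsection{Rational curves in the fibres}\label{subsec:curves}

Choose a positive definite $3$-space $W\subset\Lambda_\R$ such that the orthogonal projection $p_W$ is injective on every rational $2$-plane. This excludes only countably many proper algebraic subsets of the Grassmannian. In particular $W^\perp\cap\Lambda=0$, so $W$ is the space of self-dual classes of a hyperk\"ahler K3 surface $S$ (see \cite[Chapter 7]{Hu}).

The twistor space of $S$ is a smooth family of K3 surfaces $Z\ra\PP^1$, differentiably isomorphic to $S\times S^2\ra S^2$. Its fibres correspond to the unit vectors $\kappa\in W$. The class $\kappa$ is K\"ahler on the corresponding fibre, whose N\'eron--Severi lattice is $\{v\in\Lambda\,|\,p_W(v)\in\R\kappa\}$. The period map $\wp$ identifies $\PP^1$ with the conic cut out by $\PP(W_\C)$ on the period quadric $Q\subset\PP(\Lambda_\C)$.

\begin{lem}\label{lem:curves}
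For every root $\delta\in\Lambda$ there is a fibre of $Z$ containing a $(-1,-1)$-curve of class $\delta$. Distinct roots give distinct fibres.
\end{lem}

\proof Take $\kappa$ to be a positive multiple of $p_W(\delta)$. By the choice of $W$, the N\'eron--Severi lattice of this fibre is $\Z\delta$. Since $\delta\cdot\kappa>0$, the fibre determines $\delta$, and by Riemann--Roch $\delta$ is the class of a curve $C$, which must be smooth and rational.

The normal bundle of $C$ in $Z$ is an extension of $\OO$ by $\OO(-2)$. If it split, $C$ would deform to first order with the fibre, and the conic would be tangent to $\delta^\perp$. But the conic meets $\delta^\perp$ in the two distinct points corresponding to $\pm\kappa$. Hence the normal bundle is $\OO(-1)^2$.\endproof

Following \cite{Le}, we let $Z_n$ be the pull-back of $Z$ by a map $\PP^1\ra\PP^1$ of degree $n\geq1$. We choose this map so that its critical values avoid the countably many points given by Lemma \ref{lem:curves}. Then for each root $\delta$ the threefold $Z_n$ contains $n$ $(-1,-1)$-curves of class $\delta$, and no two of all these curves lie in the same fibre.

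Let $x$ be the class of a fibre. As $Z_n$ is diffeomorphic to $S\times S^2$, its Euler characteristic is $48$ and $H^2(Z_n,\Z)=\Lambda\oplus\Z x$. We have $x^2=0$ and
\begin{equation}\label{eq:Zn}
\mu(x,y,y')=y\cdot y',\qquad p_1(x)=-48,\qquad\mu|_\Lambda=0,\qquad p_1|_\Lambda=0,
\end{equation}
where $y,y'\in\Lambda$. The Hodge bundle has degree $-2n$, so $c_1(Z_n)=(2n+2)x$.

If we contract one of these curves, the threefold acquires a node. The fibre through it is a Cartier divisor with an isolated singularity, so it is normal, and it is the K3 surface with the $(-2)$-curve contracted. The local equation is therefore $u_1^2+u_2^2+u_3^2=t^2$, where $t$ is a coordinate on the base. Both small resolutions are smooth over the base (see \cite{At}). Hence the flop of the curve is again a smooth family of K3 surfaces, with the same period map.

A flop preserves $H^2$, $c_1$ and the Euler characteristic. If $l$ is the linear form on $H^2$ given by the degree on the flopped curve, the usual computation on the common blow-up shows that the flop replaces $(\mu,p_1)$ by
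\begin{equation}\label{eq:flop}
(\mu-l^3,\ p_1-4l).
\end{equation}

\subsection{Existence of a smoothing}\label{subsec:smoothing}

On a Calabi--Yau threefold, the contraction of a set of $(-1,-1)$-curves can be smoothed only if their classes satisfy a linear relation (see \cite{Fr}). In our situation no relation is needed.

\begin{prop}\label{prop:smoothing}
Let $f:Y\ra\PP^1$ be obtained from $Z_n$ by flopping finitely many of the curves above. Let $g:Y\ra\overline Y$ be the contraction of finitely many further curves $C_1,\dots,C_N$ among them. Then $\overline Y$, together with its map $\overline f$ to $\PP^1$, deforms to a smooth threefold $X$ with a holomorphic map to $\PP^1$.
\end{prop}

\proof Write $B=\PP^1$. The map $\overline f$ is flat, and its fibres are K3 surfaces with at most one node. Its cotangent complex is thus the sheaf $\Omega_{\overline Y/B}$, which locally has a free resolution of length one compatible with restriction to the fibres. The deformations of $\overline Y$ over the fixed curve $B$ have tangent space $\Ext^1(\Omega_{\overline Y/B},\OO)$ and obstructions in $\Ext^2(\Omega_{\overline Y/B},\OO)$.

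Let $\overline S$ be a fibre. The symplectic form identifies $T_{\overline S}$ with its dual, the sheaf of reflexive $1$-forms. This sheaf has no global sections, since they extend to the K3 surface resolving $\overline S$. By Serre duality $H^0(T_{\overline S})=H^2(T_{\overline S})=0$. The local to global spectral sequence shows that $\Ext^i(\Omega_{\overline S},\OO)=0$ for $i\neq1$, and that for a nodal fibre the map
\begin{equ}\label{eq:localglobal}
\Ext^1(\Omega_{\overline S},\OO)\longrightarrow H^0(\mathcal Ext^1(\Omega_{\overline S},\OO))=\C
\end{equ}
is surjective. By base change, the relative Ext sheaf $\mathcal F:=\mathcal Ext^1_{\overline f}(\Omega_{\overline Y/B},\OO)$ is a vector bundle with fibres $\Ext^1(\Omega_{\overline S},\OO)$, and the other relative Ext sheaves vanish. So the tangent space is $H^0(B,\mathcal F)$ and the obstructions lie in $H^1(B,\mathcal F)$.

The map $Lg^*\Omega_{\overline Y/B}\ra\Omega_{Y/B}$ and the equality $Rg_*\OO_Y=\OO_{\overline Y}$ give a morphism $R^1f_*T_{Y/B}\ra\mathcal F$, which is an isomorphism outside finitely many points. By the local Torelli theorem, its source is the pull-back of $T_Q$ by the period map. It is globally generated because $Q$ is homogeneous. Hence $\mathcal F$ is generically generated by its sections, so it is a sum of line bundles of non-negative degree. In particular $H^1(B,\mathcal F)=0$, and there is a section $\xi$ of $\mathcal F$ whose image under \eqref{eq:localglobal} is non-zero for every nodal fibre.

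The first order deformation $\xi$ therefore extends to a formal one. This is a formal arc in a complex space, namely the relative Douady space of maps to $B$ over the Kuranishi space of $\overline Y$ (see \cite{Gr}, \cite{Po}). By Artin approximation \cite{Ar} there is a deformation over a disc whose first order term is $\xi$.

Near a node this deformation has an equation $u_1^2+u_2^2+u_3^2=h(t,\varepsilon)$, with $h(t,0)=t^2$ and $\partial_\varepsilon h(0,0)\neq0$. For small $\varepsilon\neq0$ the function $h(\cdot,\varepsilon)$ has two simple zeros, so the deformed threefold is smooth.\endproof

The topology of $X$ is given by the following well known argument (see \cite{Cl}).

\begin{lem}\label{lem:conifold}
The threefold $X$ is simply connected and has Euler characteristic $48-2N$. Moreover
$$H_2(X,\Z)=H_2(Y,\Z)/\langle C_1,\dots,C_N\rangle.$$
Under the dual inclusion $H^2(X,\Z)\subset H^2(Y,\Z)$, the forms $\mu$ and $p_1$ of $X$ are the restrictions of those of $Y$, and $c_1(X)=c_1(Y)$.
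\end{lem}

\proof The manifold $Y$ is simply connected, being a K3 bundle over $S^2$. Up to homotopy, $\overline Y$ is obtained from $Y$ by attaching $3$-cells along the curves $C_i$. It is also obtained from $X$ by attaching $4$-cells along the $N$ vanishing $3$-spheres. This gives $\pi_1(X)$, $H_2(X,\Z)$ and the Euler characteristic.

The smooth locus $Y^\circ$ of $\overline Y$ is diffeomorphic to the complement of the curves in $Y$, and to the complement of the spheres in $X$, compatibly with the almost complex structures up to homotopy. The restrictions from $H^2(X)$ and $H^2(Y)$ to $H^2(Y^\circ)$ are injective, which gives the assertion about $c_1$. Finally $H^2(X)=H^2(\overline Y)=H^2_c(Y^\circ)$, so $\mu$ and $p_1$ can be computed on $Y^\circ$.\endproof

\subsection{The proof of Theorem \ref{thm:K3}}\label{subsec:proofK3}

It remains to choose the curves to flop and the curves to contract. We need two lemmas on lattices.

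\begin{lem}\label{lem:embedding}
Let $L$ be an even lattice of rank at most $2$, possibly degenerate. There is a primitive embedding $L\subset\Lambda$ such that:
\begin{enumerate}
\item every linear form on $L$ is the product with a root of $\Lambda$;
\item $L^\perp$ has a basis consisting of roots.
\end{enumerate}
\end{lem}

\proof Let $u_i,v_i$ be the standard basis of the $i$-th copy of $U$, and let $\beta$ be a root of $E_8^{\oplus2}$. If $(a_{ij})$ is the Gram matrix of a basis $(y_i)$ of $L$, we send $y_i$ to
$$u_i+\frac{a_{ii}}2v_i+\sum_{j<i}a_{ij}v_j.$$
This is an isometric map to $U^{\oplus2}$. It is a primitive embedding, since the products with the $v_j$ give the dual basis of $(y_i)$. For the same reason every linear form on $L$ is the product with a vector $v\in\langle v_1,v_2\rangle$, and hence with the root $v+\beta$.

We have $L^\perp=L'\oplus U\oplus E_8^{\oplus2}$ with $L'\subset U^{\oplus2}$. A basis of roots is given by the simple roots of $E_8^{\oplus2}$, by $u_3+\beta$ and $v_3+\beta$, and by the vectors $w+u_3-(1+w^2/2)v_3$, where $w$ runs through a basis of $L'$.\endproof

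\begin{lem}\label{lem:cubes}
Let $L$ be a free abelian group of rank at most $2$. Every pair $(\mu,p_1)$ of a symmetric trilinear form and a linear form on $L$ satisfying the congruences of Theorem \ref{thm:wall} is a finite sum of pairs $(-l^3,-4l)$ with $l\in L^*$.
\end{lem}

\proof Replacing $l$ by $-l$ changes the sign of the pair, so these sums form a group. All its elements satisfy the congruences.

In rank $2$ the form $\mu$ is a vector $(\mu_{111},\mu_{112},\mu_{122},\mu_{222})$ whose two middle entries have the same parity. It is thus an integral combination of
$$(1,0,0,0),\qquad(0,0,0,1),\qquad(1,1,1,1),\qquad(1,-1,1,-1),$$
which are cubes of linear forms. In rank $1$ the form $\mu$ is a multiple of a cube. So we may assume that $\mu=0$, and then $p_1=24l$ for some $l\in L^*$. We conclude since $(0,24l)=8(l^3,4l)-((2l)^3,8l)$.\endproof

\begin{proof}[Proof of Theorem \ref{thm:K3}]
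Up to changing the sign of $x$ we have $p_1(x)=-48$. Write $H^2(M,\Z)=L\oplus\Z x$, and give $L$ the bilinear form $\mu(x,\cdot,\cdot)$. This form is even by Theorem \ref{thm:wall}, because $x^2=0$. We embed $L$ in $\Lambda$ as in Lemma \ref{lem:embedding}.

By Lemmas \ref{lem:embedding} and \ref{lem:cubes} there is a finite list of roots, inducing linear forms $l_j$ on $L$, such that $\sum_j(-l_j^3,-4l_j)$ is the restriction to $L$ of the pair $(\mu,p_1)$ of $M$. We form a second list of roots, consisting of a basis of $L^\perp$ and of $b_3(M)/2$ further roots of $L^\perp$. If $n$ is large enough, all the entries of the two lists are represented by distinct $(-1,-1)$-curves of $Z_n$. We flop the curves of the first list, we contract those of the second, and we let $X$ be the smoothing given by Proposition \ref{prop:smoothing}.

By Lemma \ref{lem:conifold}, $X$ is simply connected and $H_2(X,\Z)\simeq(\Lambda/L^\perp)\oplus\Z$ is torsion free. Moreover $c_1(X)=(2n+2)x$, so $X$ is a Wall manifold. Since $L$ is primitive, $H^2(X,\Z)=L\oplus\Z x$. By \eqref{eq:Zn} and \eqref{eq:flop}, the forms $\mu$ and $p_1$ of $X$ are those of $M$. The number of contracted curves is $N=23-b_2(M)+b_3(M)/2$, so the Euler characteristic of $X$ is $2+2b_2(M)-b_3(M)$, and $b_3(X)=b_3(M)$.

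By Theorem \ref{thm:wall}, $X$ is diffeomorphic to $M$. Finally, $c_2\cdot x=24$ because the general fibre is a K3 surface. Hence $c_1c_2=48(n+1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fake}]
We apply the previous construction with $L=0$, with no flops, and contracting $22$ curves whose classes form a basis of $\Lambda$. These roots are distinct, so every $n\geq1$ is allowed. The resulting threefolds $X$ have $c_1c_2=48(n+1)$. They are Wall manifolds with $H^2=\Z x$, $b_3=0$, $\mu=0$ and $p_1(x)=-48$, so they are all diffeomorphic. They are not homeomorphic to $S^2\times S^4$, by the topological invariance of the rational Pontryagin classes.

Let $y$ be a generator of $H^4(X,\Z)$. As $X$ has real dimension $6$, the only obstruction to representing $y$ by a map $X\ra S^4$ is $Sq^2y=w_2y$, which is zero. The product of such a map with $X\ra\PP^1$ is a map $X\ra S^2\times S^4$ inducing an isomorphism on integral cohomology. By Whitehead's theorem it is a homotopy equivalence.
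\end{proof}

\end{document}
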